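\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bdry}{\partial}
\DeclareMathOperator{\Int}{Int}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}

\begin{document}

\title{Rational Seifert surfaces and grid number $1$ knots in lens spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a knot of order $s\geq 2$ in a lens space has grid number $1$ if it has a rational Seifert surface $S$ with $-\chi(S)+\ell<s$. Here $\ell\leq s/2$ is a linking number that depends only on the homology class of the knot. This covers every non-null homologous knot of rational genus at most $1/4$, and also families whose rational genus tends to $1/2$. As corollaries, we prove the Berge conjecture for knots of genus at most $9$ and settle the last case of the Goda--Teragaito conjecture.
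\end{abstract}

\maketitle

\section{Introduction}

A \emph{rational Seifert surface} for a knot $K$ is a connected oriented surface, properly embedded in the exterior $E(K)$, whose boundary is a coherently oriented family of essential curves. Baker lists the non-null homologous knots in lens spaces for which this surface can be a once-punctured torus, and finds that all of them have grid number $1$, \cite[Theorems 1.1 and 1.10]{Bak11}. We extend this classification to surfaces of any genus and any number of boundary components, subject to one inequality. See Theorem~\ref{thm:main}.

Throughout, $X$ is a lens space of finite order $r\geq2$, and $K\subset X$ is a knot whose homology class has order $s\geq2$. The boundary of a rational Seifert surface $S$ for $K$ meets a meridian $s$ times. The \emph{rational genus} of $K$ is the least value of $\max\{0,-\chi(S)\}/2s$. Grid number $1$ knots, also called \emph{simple} knots, are defined in \S\ref{sec:grid}. Each nonzero class of $H_1(X)$ contains exactly one.

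A \emph{core} of $X$ is a knot whose exterior is a solid torus. The Heegaard torus is unique up to isotopy \cite{BO83}, so every core is isotopic to one of the cores $c_a$, $c_b$ of a fixed genus one splitting. For a core $c$, define the integer $\ell(c)$ by
\[ \operatorname{lk}(K,c)\equiv\pm\,\ell(c)/s \pmod 1, \qquad 0\leq \ell(c)\leq s/2, \]
and put $\ell(K)=\max\{\ell(c_a),\ell(c_b)\}$. This number depends only on $\pm[K]$. Since $c$ generates $H_1(X)$ and the linking form is nonsingular, $\ell(c)$ is prime to $s$.

\begin{thm}\label{thm:main}
Let $K$ be a knot of order $s\geq2$ in a lens space. If $K$ has a rational Seifert surface $S$ with
\begin{equation}\label{eq:main}
-\chi(S)+\ell(K)<s,
\end{equation}
then $K$ has grid number $1$. In particular, a homology class contains at most one such knot up to isotopy.
\end{thm}

\begin{proof}
We may take $S$ to have maximal Euler characteristic. By Lemma~\ref{lem:onebridge} it is enough to show that $K$ is $1$--bridge. This is clear if $K$ lies on a Heegaard torus. Otherwise Proposition~\ref{prop:core} gives a core $c$, disjoint from $K$, that meets $S$ in $\ell(c)$ points of the same sign.

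Let $V=X-N(c)$ and $Q=S\cap V$. The winding number of $K$ in the solid torus $V$ is nonzero because $[K]\neq0$. The boundary of $Q$ is coherently oriented on both $\bdry V$ and $\bdry N(K)$, and
\[ -\chi(Q)=-\chi(S)+\ell(c)<s. \]
By Theorem~\ref{thm:solidtorus}, $K$ is $1$--bridge in $V$, and hence in $X$.
\end{proof}

\begin{thm}\label{thm:quarter}
A non-null homologous knot of rational genus at most $1/4$ in a lens space has grid number $1$.
\end{thm}

\begin{proof}
Choose $S$ with $-\chi(S)\leq s/2$. If $s\geq3$ then $\ell(K)<s/2$, since $\ell(K)$ is prime to $s$, and so \eqref{eq:main} holds. It also holds if $s=2$ and $\chi(S)\geq0$. There remains $s=2$ and $\chi(S)=-1$. Then $|\bdry S|$ is odd and divides $2$, so $S$ is a once-punctured torus and \cite[Theorem 1.10]{Bak11} applies.
\end{proof}

A once-punctured torus belongs to a non-null homologous knot exactly when its boundary is not a longitude. The next corollary allows any number of punctures.

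\begin{cor}\label{cor:genusone}
Suppose a knot in a lens space has a genus one rational Seifert surface whose boundary components are not longitudes. Then the knot has grid number $1$.
\end{cor}

\begin{proof}
If there are $n$ boundary components then $-\chi(S)=n$ and $s\geq 2n$.
\end{proof}

\begin{cor}\label{cor:planar}
Suppose a non-null homologous knot in a lens space has a planar rational Seifert surface with $n$ boundary components, where $n\leq4$ or $n=6$. Then the knot has grid number $1$.
\end{cor}

\begin{proof}
Here $-\chi(S)=n-2$ and $n$ divides $s$. Theorem~\ref{thm:quarter} applies unless $n=s=6$. In that case $\ell(K)=1$ and \eqref{eq:main} holds.
\end{proof}

\begin{remark}
The closest earlier result is Baker's theorem that $K$ is $1$--bridge when $\bdry S$ is connected and $-\chi(S)<s/2$, \cite{Bak06}. It is the starting point of \cite{Bak11}. We do not use it, and our argument gives a short new proof of it. For arbitrary $\bdry S$, Calegari and Gordon classify the knots in lens spaces of rational genus less than $1/24$, \cite[Theorem 5.2]{CG13}. Boyer, Gordon, and Zhang keep the once-punctured torus and pass to small Seifert fibered fillings at distance at least $4$, \cite{BGZ}.

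Greene, Liang, and Luecke determine the grid number $1$ knots with planar rational Seifert surfaces, \cite{GLL}, so the knots of Corollary~\ref{cor:planar} appear on their list. Karatzas shows that for $n\leq4$ these knots are not hyperbolic, provided $X$ contains no Klein bottle, \cite{Kar26}.
\end{remark}

\subsection{Lens space surgeries on knots in $S^3$.}

Suppose integral surgery of slope $r\geq2$ on a knot $J\subset S^3$ of genus $g$ gives $X$, and let $K_J\subset X$ be the dual knot. Then $s=r$, and for a minimal genus surface \eqref{eq:main} becomes
\begin{equation}\label{eq:berge}
2g-1+\ell(K_J)<r.
\end{equation}
The Berge conjecture says that $J$ is doubly primitive with surface slope $r$, or equivalently that $K_J$ has grid number $1$, \cite{Ber}. It was known for $r\geq4g-1$ \cite{Bak06}, for tunnel number one knots \cite{LMP25}, and for $g\leq5$ by recent work of Schmalian and Sivek \cite{SS}. Theorem~\ref{thm:main} proves it whenever \eqref{eq:berge} holds.

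We will use one fact about genus. If $J$ is nontrivial then $r\geq2g$ by \cite[Theorem 1.4]{Gre13}, and Ni and Wu show that $K_J$ then has the least rational genus in its homology class, \cite[Theorem 1.2]{NW14} (see Lemma~\ref{lem:floer}). Consequently two knots in $S^3$ with homologous duals in $X$ have the same genus.

\begin{cor}\label{cor:unique}
Suppose $r$--surgery on $B\subset S^3$ is the lens space $X$ and $B$ satisfies \eqref{eq:berge}. Let $J$ be a knot whose $r$--surgery is identified with $X$, preserving orientation.
\begin{enumerate}
\item If $[K_J]=\pm[K_B]$, then $K_J$ has grid number $1$ and $J=B$.
\item If $r$ is an odd prime power or twice one, then $J=B$. That is, $r$ is a characterizing slope for $B$.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), $J$ has the same genus as $B$ and so also satisfies \eqref{eq:berge}. By Theorem~\ref{thm:main}, $K_J$ and $K_B$ have grid number $1$ and are isotopic as unoriented knots. Hence $J=B$ by \cite{GL89}.

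In (2), both duals generate $H_1(X)$ and they have the same self-linking number $\pm1/r$. Thus $[K_J]=x[K_B]$ with $x^2\equiv1 \pmod r$. For these $r$ this forces $x\equiv\pm1$, and (1) applies.
\end{proof}

\begin{cor}\label{cor:torus}
Let $u,v\geq2$ be coprime. Corollary~\ref{cor:unique} applies to the torus knot $T_{u,v}$ with $r=uv\pm1$, and to its $(2,2uv\pm1)$--cable with $r=4uv\pm1$.
\end{cor}

\begin{proof}
Both surgeries are fillings of the exterior of $T_{u,v}$ at distance one from the fiber slope, \cite{BL89}. So the two exceptional fibers of this exterior become $c_a$ and $c_b$. They link $T_{u,v}$ respectively $u$ and $v$ times, and $2g-1=uv-u-v$. Therefore $2g-1+\ell\leq uv-\min\{u,v\}<r$. They link the cable $2u$ and $2v$ times, and $2g-1=r-2u-2v$. Therefore $2g-1+\ell\leq r-2\min\{u,v\}<r$.
\end{proof}

\begin{cor}[The Goda--Teragaito conjecture \cite{GT00}]\label{cor:gt}
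If a hyperbolic knot $J\subset S^3$ of genus $g$ has a lens space surgery of slope $r>0$, then $J$ is fibered and $2g+8\leq r\leq4g-1$.
\end{cor}

\begin{proof}
The slope is integral by \cite{CGLS87}, fiberedness is in \cite{Ni07}, and the upper bound is in \cite{Bak06}. Greene proves the lower bound with two possible exceptions: $r=14$ with the same surgery as $T_{3,5}$, and $r=19$ with the same surgery as $T_{4,5}$. See \cite[Theorem 1.4]{Gre13} and \cite[\S5.2]{Gre15}. Since $-1$ is not a square modulo $14$ or $19$, the linking form shows that these identifications preserve orientation. Corollaries~\ref{cor:unique} and \ref{cor:torus} then make $J$ a torus knot.
\end{proof}

The exception $r=14$ was recently removed by Guo \cite{Guo} and by Schmalian and Sivek \cite{SS}. The exception $r=19$ was left open there.

\begin{cor}\label{cor:smallgenus}
The Berge conjecture holds if $g\leq9$ or $r\leq29$.
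\end{cor}

\begin{proof}
Theorem~\ref{thm:quarter} handles $r\geq4g-2$, so we may assume $r\leq33$. By Greene's realization theorem \cite{Gre13}, $K_J$ is homologous in $X$ to the dual of a Berge knot $B$. Then $B$ has genus $g$, and it suffices to check \eqref{eq:berge} for $B$. This is immediate for the unknot, and Corollary~\ref{cor:torus} covers torus knots and cables. The other classes with $r\leq33$ on Berge's list (\cite{Ber}; see also \cite{Ras}) are the following.
\[
\begin{array}{c|ccccccc}
r&18&19&27&30&31&31&32\\ \hline
\{\ell(c_a),\ell(c_b)\}&5,7&7,8&8,10&7,13&7,9&12,13&5,13\\
g&5&5&8&10&10&11&11\\
2g-1+\ell&16&17&25&32&28&34&34
\end{array}
\]
Only the first three columns have $g\leq9$ or $r\leq29$, and they satisfy \eqref{eq:berge}.
\end{proof}

\begin{remark}
For $T_{u,v}$ with $u,v\to\infty$, the rational genus of the dual tends to $1/2$. So Theorem~\ref{thm:main} reaches well past the bound in Theorem~\ref{thm:quarter}. It also applies to infinitely many hyperbolic knots. For $j\geq2$, the Berge knot of class $(j,j+1)$ on the fiber of the trefoil has $r=3j^2+3j+1$, $2g-1=r-4j-2$, and $\ell=3j+2$. The case $j=2$ is the $(-2,3,7)$ pretzel knot.
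\end{remark}

\subsection{The linking term.}
One would like to delete $\ell(K)$ from \eqref{eq:main}.

\begin{question}\label{q:full}
Does $-\chi(S)<s$ imply that $K$ has grid number $1$?
\end{question}

A positive answer is predicted by \cite[Conjecture 1.5]{BGH08} and would imply the Berge conjecture. We do not answer this question. Proposition~\ref{prop:core} and Lemma~\ref{lem:onebridge} do hold in this whole range. The loss occurs when we drill out $c$, which lowers $\chi(S)$ by $\ell(c)$. The maximum in the definition of $\ell(K)$ appears because we cannot choose which of the two cores Proposition~\ref{prop:core} produces.

\section{Preliminaries}

\subsection{Bridge position and grid number $1$ knots.}\label{sec:grid}
A properly embedded arc in a solid torus is \emph{trivial} if it is parallel into the boundary. A knot in $X$ is \emph{$1$--bridge} if it meets each solid torus of some genus one splitting in one trivial arc. A knot in a solid torus $V$ is \emph{$1$--bridge in $V$} if it is isotopic to the union of a trivial arc and an arc in $\bdry V$. If $V$ is a Heegaard solid torus of $X$, such a knot is $1$--bridge in $X$.

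Take meridional disks of the two Heegaard solid tori whose boundaries meet in $r$ points. A knot has \emph{grid number $1$} if it is isotopic to a union of two arcs, one properly embedded in each disk.

\subsection{Knot Floer homology.}
Work over $\F=\Z/2$, and call $K$ \emph{Floer simple} if $\HFK(X,K)$ has rank $r$. The next lemma is due to Rasmussen \cite{Ras} and Hedden \cite{Hed11} for knots dual to surgeries on $S^3$. We include a proof that applies to every homology class.

\begin{lemma}\label{lem:floer}
If $-\chi(S)<s$ then $K$ is Floer simple.
\end{lemma}

\begin{proof}
By a theorem of Ni, the largest and smallest Alexander gradings of $\HFK(X,K)$ differ by $1-\chi(S)/s$ when $S$ has minimal genus; see \cite[Theorem 2.2]{NW14}. So they differ by less than $2$. Let $C$ be the summand of $\HFK(X,K)$ lying over one Spin$^c$ structure of $X$. Its Alexander gradings differ by integers, so $C=C_0\oplus C_1$ is supported in two adjacent gradings.

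The reduced knot Floer complex is $C\otimes\F[U,V]$ with differential $\sum\bdry_{ij}U^iV^j$. Here $\bdry_{00}=0$, and $\bdry_{ij}$ shifts the Alexander grading by $i-j$. Thus the only vertical and horizontal terms are $\bdry_{01}\colon C_1\to C_0$ and $\bdry_{10}\colon C_0\to C_1$. Each of these differentials computes $\widehat{\mathit{HF}}(X)$ in one Spin$^c$ structure, which has rank one. Hence $\dim C=2k+1$ for some $k$, and both maps have rank $k$.

The coefficient of $UV$ in the square of the differential gives $\bdry_{01}\bdry_{10}+\bdry_{10}\bdry_{01}=0$. The two terms act on different summands, so each vanishes. Then $\dim C_0\geq2k$ and $\dim C_1\geq2k$. This gives $4k\leq2k+1$, so $k=0$.
\end{proof}

\begin{lemma}\label{lem:onebridge}
If $K$ is $1$--bridge and $-\chi(S)<s$, then $K$ has grid number $1$.
\end{lemma}

\begin{proof}
Hedden shows that a Floer simple $1$--bridge knot in a lens space has grid number $1$, \cite[Proposition 3.3]{Hed11}. Apply Lemma~\ref{lem:floer}.
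\end{proof}

\subsection{Thin position.}
We need the following standard consequence of thin position. It is due to Gabai \cite[Lemma 4.4]{Gab87} in $S^3$ and to Rieck \cite{Rie00} for general Heegaard splittings. For its use with rational Seifert surfaces in lens spaces see \cite[\S4]{Bak11} and \cite{Bak06}.

\begin{lemma}\label{lem:thin}
Let $S$ be a rational Seifert surface for $K$ of maximal Euler characteristic, and suppose $K$ is not isotopic into a Heegaard torus. Then there is a Heegaard torus $\hat T$, transverse to $K$ and meeting it, such that after an isotopy of $S$ the surface $T=\hat T\cap E(K)$ satisfies:
\begin{itemize}
\item $T$ is transverse to $S$, and each component of $\bdry T$ meets $\bdry S$ in $s$ points;
\item no arc of $S\cap T$ is boundary parallel in $S$.
\end{itemize}
\end{lemma}

\section{Graphs of intersection}\label{sec:graphs}

In this section $K$ is an oriented knot in $Y$, which is either a lens space or a solid torus. Let $Q$ be an oriented surface properly embedded in $Y-N(K)$. Assume that the curves of $\bdry Q$ on $\bdry N(K)$ are essential, run in the direction of $K$, and meet a meridian in $s>0$ points altogether. Assume also that $Q$ has no closed component and no disk component with boundary on $\bdry Y$.

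Let $\hat F$ be an oriented surface properly embedded in $Y$ that meets $K$ transversally in $t>0$ points. The \emph{vertices} are the $t$ meridional disks in which $\hat F$ meets the neighborhood of $K$. Each has the sign of the corresponding point of $\hat F\cap K$. Arrange that $F=\hat F-N(K)$ is transverse to $Q$ and that each vertex meets $\bdry Q$ in $s$ points. The \emph{edges} are the arcs of $F\cap Q$.

The orientations of $F$ and $Q$ orient each edge. Whether an endpoint is initial or terminal is determined by its sign as a point of $\bdry F\cap\bdry Q$. Fix conventions so that
\begin{equation}\label{eq:parity}
\text{edges leave positive vertices and enter negative vertices.}
\end{equation}
This is the parity rule of \cite{CGLS87}. In particular no edge has both ends on one vertex. So each vertex $x$ meets exactly $s$ edges, its \emph{$x$--edges}.

\begin{lemma}\label{lem:xface}
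If $-\chi(Q)<s$ then, for every vertex $x$, some component $D$ of $Q$ cut along the $x$--edges is a disk. The boundary of $D$ contains an $x$--edge.
\end{lemma}

\begin{proof}
The cut surface has Euler characteristic $\chi(Q)+s>0$ and no closed component, so it has a disk component. Every curve of $\bdry Q$ on $\bdry N(K)$ meets $x$. Hence a disk component without an $x$--edge would be a component of $Q$ with boundary on $\bdry Y$.
\end{proof}

Let $\kappa$ be an arc that meets $\hat F$ only in its endpoints, arriving at both from the same side. Thicken it to a $1$--handle $H$ attached to $\hat F$, and write $\bdry_vH$ for the annular side of $H$. A \emph{Scharlemann disk of length $m\geq1$} for $\kappa$ is an embedded disk $f$ with interior disjoint from $H$ whose boundary alternates between $m$ arcs in $\hat F$ and $m$ spanning arcs of $\bdry_vH$. The latter are its \emph{corners}, and $\bdry f$ must traverse them all in the same direction. We allow $\Int f$ to cross $\hat F$ in circles.

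The next lemma is due to Hayashi and Motegi \cite{HM97}, following \cite[\S2.6]{CGLS87}.

\begin{lemma}\label{lem:scharlemann}
Let $D$ be as in Lemma~\ref{lem:xface}, and suppose no $x$--edge has an endpoint on $\bdry Y$. Then $D$ contains a Scharlemann disk for one of the arcs into which $\hat F$ cuts $K$.
\end{lemma}

\begin{proof}
The $x$--edges do not cut the curves of $\bdry Q$ on $\bdry Y$, so $D$ is disjoint from $\bdry Y$. Number the vertices $0,\dots,t-1$ along $K$ with $x=0$, and label each endpoint of an edge by its vertex. Orient $\bdry D$ as a boundary. It alternates between $x$--edges and arcs of $\bdry Q$, and these arcs have no label $0$ in their interiors.

Give each labeled point of $\bdry D$ a height equal to its label, except that a point labeled $0$ at the terminal end of one of these arcs gets height $t$. Along each arc of $\bdry Q$, height increases by one from each labeled point to the next. Along each $x$--edge in $\bdry D$, height decreases, since the edge either starts at height $t$ or ends at height $0$.

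Suppose $D$ has $k$ edges in its interior. They cut $D$ into $k+1$ faces. Each of these edges joins distinct heights, so it ascends in the boundary of exactly one of its two adjacent faces. Therefore some face $f$ has no ascending edge.

Say $f$ has $m$ edges. Its $m$ corners each rise by one and its $m$ edges each drop by at least one. So every edge drops by exactly one, and all the corners run from the same height $i$ to $i+1$. The two corresponding vertices are joined by an edge and so have opposite signs. Thus the arc $\kappa$ of $K$ between them reaches both from the same side of $\hat F$. Along all of its edges $f$ lies on this side, so no edge occurs twice in $\bdry f$. Hence $f$ is a Scharlemann disk for $\kappa$.
\end{proof}

\section{Scharlemann disks and cores}

\begin{lemma}\label{lem:trivial}
Let $\kappa$ be a properly embedded arc in a solid torus $U$. If $U$ contains a properly placed Scharlemann disk $f$ for $\kappa$, meaning one with $\hat F=\bdry U$ and $\Int f\subset\Int U$, then $\kappa$ is trivial.
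\end{lemma}

\begin{proof}
Let $M$ be the exterior of $\kappa$ in $U$. It is irreducible and has boundary of genus two. The core curve $\mu$ of $\bdry_vH$ has intersection number $m\neq0$ with $f$. So $\bdry f$ is non-separating, and cutting $M$ along $f$ gives an irreducible manifold $M'$ bounded by a torus.

Choose a loop $\omega\subset M$ that generates $H_1(U)$. The class $m[\omega]-(\omega\cdot f)[\mu]$ has intersection number zero with $f$, so it comes from $H_1(M')$. Its image in $H_1(U)$ is $m$ times a generator. Hence $M'$ does not lie in a ball in $U$.

Push $M'$ into $\Int U$. The torus $\bdry M'$ compresses in $U$. A compression on the outside would give a sphere bounding a ball that contains $M'$. So it compresses on the inside, $M'$ is a solid torus, and $M$ is a genus two handlebody.

Attaching a $2$--handle to $M$ along $\mu$ gives the solid torus $U$. By \cite[Theorem 1]{Gor87}, a curve on a handlebody along which $2$--handle attachment yields a handlebody meets the boundary of some compressing disk exactly once. Such a disk for $\mu$ shows that $\kappa$ is trivial.
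\end{proof}

Given a Scharlemann disk $f$ and an arc $\gamma\subset f$ joining two different corners, let $\bar\gamma$ be the knot formed by closing up $\gamma$ with an unknotted arc in the ball $H$.

\begin{lemma}\label{lem:corearc}
Let $\hat T$ be a Heegaard torus of $X$, and let $f$ be a Scharlemann disk of length $m\geq2$ with $\hat F=\hat T$. Then $f$ contains an arc $\gamma$ joining two different corners such that $\bar\gamma$ is a core of $X$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\hat T$ be the union of the edges of $f$ and the two ends of $H$. This set is connected. Among the Heegaard tori that agree with $\hat T$ near $\Gamma$ and miss the rest of $H$, choose $\hat T$ to meet $\Int f$ transversally in the fewest circles.

\emph{Case 1: $\Int f$ meets $\hat T$.} Let $d\subset\Int f$ be an innermost disk. If $\bdry d$ bounded a disk in $\hat T-\Gamma$, replacing that disk by $d$ would give a Heegaard torus with fewer circles. So surgery on $\hat T$ along $d$ produces a sphere containing $\Gamma$. Continue to surger along innermost disks of $f$, always keeping the component that contains $\Gamma$. We obtain a sphere $\Sigma\supset\Gamma$ that misses $\Int f$ and meets $H$ only in its ends.

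The side of $\Sigma$ containing $H\cup f$ contains a punctured lens space of order $m\geq2$. Since $X$ is irreducible, the other side is a ball $B$. Now $U=B\cup H$ is a solid torus, and $\bdry f$ runs $m$ times along it. A neighborhood of $U\cup f$ is a punctured lens space, so its complement is a ball. Thus the exterior of $U$ is a solid torus. If $\gamma$ is parallel in $f$ to an edge, then $\bar\gamma$ is the core of $U$.

\emph{Case 2: $\Int f$ misses $\hat T$.} Let $U$ be the Heegaard solid torus containing $f$ and $\kappa$.

Suppose first that $m=2$. Extending the two corners radially to $\kappa$ turns $f$ into a M\"obius band properly embedded in $U$, whose central curve is $\bar\gamma$. As $U$ contains no projective plane, the boundary of this band does not bound a disk in $U$. So the frontier of its neighborhood is an incompressible annulus, and is therefore boundary parallel. The parallelism lies outside the neighborhood, since the annulus winds twice around it. Hence $\bar\gamma$ is the core of $U$.

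For general $m$, Lemma~\ref{lem:trivial} shows that $U$ has a meridional disk $E$ disjoint from $H$. Disk exchanges on $E$ remove the circles of $E\cap f$. If $E\cap f$ were empty, then $f$ would lie in the solid torus obtained by cutting $U-H$ along $E$. The core curve of $\bdry_vH$ is a longitude of that solid torus, which would force $m\leq1$. So $E\cap f$ contains arcs, and we induct on their number.

Let $m\geq3$, and surger $f$ along an outermost half-disk of $E$. This yields two disks that share the $m$ corners between them. One of them, $f'$, is a Scharlemann disk of length at least $2$, and it meets $E$ in fewer arcs. By induction, or by the case of length $2$, it contains a suitable arc. This arc can be isotoped in $f'$ off the half-disk, and so into $f$.
\end{proof}

\begin{prop}\label{prop:core}
Let $K\subset X$ have order $s\geq2$, and let $S$ be a rational Seifert surface of maximal Euler characteristic. Suppose $-\chi(S)<s$ and $K$ is not isotopic into a Heegaard torus. Then $X$ has a core $c\subset E(K)$ that meets $S$ transversally in exactly $\ell(c)$ points, all of the same sign.
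\end{prop}

\begin{proof}
Take $\hat T$ as in Lemma~\ref{lem:thin}. Lemmas~\ref{lem:xface} and \ref{lem:scharlemann}, with $Q=S$ and $\hat F=\hat T$, give a Scharlemann disk $f\subset S$. Its length is at least $2$ because no edge is boundary parallel in $S$. Let $\gamma\subset f$ be the arc from Lemma~\ref{lem:corearc}. Slide its endpoints along their corners until both lie on a single meridian $\mu\subset\bdry_vH$ that meets $\bdry S$ in $s$ points.

These $s$ points have the same sign. Orient $\mu$ so that it crosses $S$ positively. The endpoints of $\gamma$ divide $\mu$ into two arcs. One of them, $\mu'$, has $j-1$ points of $\bdry S$ in its interior with $1\leq j\leq s/2$. Let $c$ be $\gamma\cup\mu'$, pushed into the interior of $E(K)$. It is isotopic in $X$ to $\bar\gamma$, so it is a core.

Follow $c$ in the direction of $\mu'$. It leaves one end of $\gamma$ on the positive side of $S$, crosses $S$ positively $j-1$ times, and arrives at the other end of $\gamma$ from the negative side. Tilting $\gamma$ out of $S$ creates exactly one more crossing, and this is also positive. So $c$ meets $S$ in $j$ points of the same sign. Finally $\operatorname{lk}(K,c)\equiv\pm j/s$ and $j\leq s/2$, so $j=\ell(c)$.
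\end{proof}

\section{Knots in solid tori}

It remains to prove the following theorem.

\begin{thm}\label{thm:solidtorus}
Let $K$ be a knot of winding number $n>0$ in a solid torus $V$. Let $Q$ be an oriented surface without closed components, properly embedded in $V-N(K)$. Suppose that on each of the two boundary tori $\bdry Q$ is a coherently oriented family of essential curves, and that $\bdry Q$ meets a meridian of $K$ minimally in $s>0$ points. If $-\chi(Q)<s$, then $K$ meets some meridional disk of $V$ in exactly $n$ points, and $K$ is $1$--bridge in $V$.
\end{thm}

\begin{remark}
The model for this statement is Gabai's theorem on knots in solid tori with solid torus surgeries \cite{Gab89}, where $Q$ is planar. Conclusions like the first one are usually obtained from sutured manifold theory; compare Taylor \cite{Tay14} and Baker--Taylor \cite{BT19}. The coherence of $\bdry Q$ on $\bdry V$ allows a direct argument.
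\end{remark}

\begin{proof}
Since $n\neq0$, the manifold $V-N(K)$ is irreducible, and $Q$ has no disk component with boundary on $\bdry V$. Compressing $Q$ and discarding closed components neither changes $\bdry Q$ nor decreases $\chi(Q)$. So assume $Q$ is incompressible.

Choose a meridional disk $\hat P$ of $V$ that meets $K$ in the fewest points, oriented so that $\hat P\cdot K=n$. Then $P=\hat P-N(K)$ is incompressible. Isotop so that $\bdry P$ and $\bdry Q$ intersect minimally and no circle of $P\cap Q$ bounds a disk in $P$ or in $Q$. We use the terminology of \S\ref{sec:graphs} with $\hat F=\hat P$.

\begin{claim}\label{claim:ends}
Every endpoint of an edge on $\bdry V$ is terminal.
\end{claim}

\begin{proof}
The curves $\bdry Q\cap\bdry V$ are coherently oriented, so their intersections with $\bdry\hat P$ all have the same sign. These endpoints are thus all initial or all terminal. By \eqref{eq:parity}, initial endpoints outnumber terminal ones on the vertices by $sn>0$. The endpoints on $\bdry V$ must make up the difference.
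\end{proof}

\begin{claim}\label{claim:positive}
Every vertex is positive.
\end{claim}

\begin{proof}
Suppose $x$ is negative. Each $x$--edge terminates at $x$, so by Claim~\ref{claim:ends} its other end is not on $\bdry V$. Lemmas~\ref{lem:xface} and \ref{lem:scharlemann} give a Scharlemann disk $f\subset Q$ of some length $m$. Its interior misses $\hat P$, because no circle of $P\cap Q$ bounds a disk in $Q$.

If $m=1$, then $f$ guides an isotopy that removes two points of $K\cap\hat P$, against the choice of $\hat P$. If $m\geq2$, then a neighborhood of $\hat P\cup H\cup f$ is a punctured lens space of order $m$. This does not embed in a solid torus.
\end{proof}

So there are exactly $n$ vertices, which is the first conclusion. Moreover every edge runs from a vertex to $\bdry\hat P$. A vertex $x$ together with its $s$ edges therefore cuts $\hat P$ into $s$ disks, the \emph{sectors} of $x$.

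\begin{claim}\label{claim:leaf}
Some vertex $x$ has all the other vertices in a single sector.
\end{claim}

\begin{proof}
Assume $n>1$ and fix a vertex $y$. For $x\neq y$, let $Z(x)$ be the set of vertices lying in sectors of $x$ that do not contain $y$. If $x'\in Z(x)$, then $x'$ and its edges lie in one such sector, and everything outside that sector lies in the same sector of $x'$ as $y$. Hence $Z(x')\subset Z(x)-\{x'\}$. A vertex for which $Z(x)$ is smallest thus has $Z(x)=\emptyset$.
\end{proof}

Take $x$ as in Claim~\ref{claim:leaf}, and choose $s-1$ of its sectors that contain no vertex. They contain no edges in their interiors, since every edge meets a vertex. They contain no circles of $P\cap Q$, since these would bound disks in $P$. Let $R\subset\hat P$ be a small regular neighborhood of the union of $x$, its edges, and these sectors. Then $R$ is a disk that meets $\bdry\hat P$ in one arc, meets $K$ in one point, and meets $Q$ in just the $x$--edges.

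Thicken $R$ to a ball $B=R\times[-1,1]$ in which $K$ and $Q$ are vertical, and let $U$ be the closure of $V-B$. As $B$ meets $\bdry V$ in a disk, $U$ is a solid torus that differs from $V$ by an isotopy. The knot $K$ meets $U$ in a single arc $\kappa$. The surface $Q\cap U$ is a copy of $Q$ cut along the $x$--edges.

By Lemma~\ref{lem:xface}, $Q\cap U$ has a disk component $D$ adjacent to an $x$--edge. The disk $D$ is properly embedded in the exterior of $\kappa$ in $U$. Its boundary meets the side of the $1$--handle around $\kappa$ in at least one spanning arc. All these arcs run in the direction of $K$, because $\bdry Q$ is coherently oriented. So $D$ is a Scharlemann disk for $\kappa$, and $\kappa$ is trivial in $U$ by Lemma~\ref{lem:trivial}.

The remaining arc $K\cap B$ is vertical in $B$, so it is isotopic rel endpoints into the disk $B\cap U\subset\bdry U$. Hence $K$ is $1$--bridge in $V$.
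\end{proof}

\begin{thebibliography}{CGLS87}

\bibitem[Bak06]{Bak06}
K.~L. Baker. Small genus knots in lens spaces have small bridge number. \emph{Algebr. Geom. Topol.}, 6:1519--1621, 2006.

\bibitem[Bak11]{Bak11}
K.~L. Baker. Once-punctured tori and knots in lens spaces. \emph{Comm. Anal. Geom.}, 19, 2011. Numbering as in arXiv:math/0612525.

\bibitem[BGH08]{BGH08}
K.~L. Baker, J.~E. Grigsby, and M.~Hedden. Grid diagrams for lens spaces and combinatorial knot Floer homology. \emph{Int. Math. Res. Not.}, 2008.

\bibitem[BT19]{BT19}
K.~L. Baker and S.~A. Taylor. Dehn filling and the Thurston norm. \emph{J. Differential Geom.}, 112, 2019.

\bibitem[Ber]{Ber}
J.~Berge. Some knots with surgeries yielding lens spaces. arXiv:1802.09722.

\bibitem[BL89]{BL89}
S.~A. Bleiler and R.~A. Litherland. Lens spaces and Dehn surgery. \emph{Proc. Amer. Math. Soc.}, 107:1127--1131, 1989.

\bibitem[BO83]{BO83}
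F.~Bonahon and J.-P. Otal. Scindements de Heegaard des espaces lenticulaires. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 16:451--466, 1983.

\bibitem[BGZ]{BGZ}
S.~Boyer, C.~McA. Gordon, and X.~Zhang. Dehn fillings of knot manifolds containing essential once-punctured tori. arXiv:1109.5151.

\bibitem[CG13]{CG13}
D.~Calegari and C.~Gordon. Knots with small rational genus. \emph{Comment. Math. Helv.}, 88:85--130, 2013.

\bibitem[CGLS87]{CGLS87}
M.~Culler, C.~McA. Gordon, J.~Luecke, and P.~B. Shalen. Dehn surgery on knots. \emph{Ann. of Math. (2)}, 125:237--300, 1987.

\bibitem[Gab87]{Gab87}
D.~Gabai. Foliations and the topology of $3$-manifolds. III. \emph{J. Differential Geom.}, 26:479--536, 1987.

\bibitem[Gab89]{Gab89}
D.~Gabai. Surgery on knots in solid tori. \emph{Topology}, 28:1--6, 1989.

\bibitem[GT00]{GT00}
H.~Goda and M.~Teragaito. Dehn surgeries on knots which yield lens spaces and genera of knots. \emph{Math. Proc. Cambridge Philos. Soc.}, 129:501--515, 2000.

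\bibitem[Gor87]{Gor87}
C.~McA. Gordon. On primitive sets of loops in the boundary of a handlebody. \emph{Topology Appl.}, 27:285--299, 1987.

\bibitem[GL89]{GL89}
C.~McA. Gordon and J.~Luecke. Knots are determined by their complements. \emph{J. Amer. Math. Soc.}, 2:371--415, 1989.

\bibitem[Gre13]{Gre13}
J.~E. Greene. The lens space realization problem. \emph{Ann. of Math. (2)}, 177:449--511, 2013.

\bibitem[Gre15]{Gre15}
J.~E. Greene. L-space surgeries, genus bounds, and the cabling conjecture. \emph{J. Differential Geom.}, 100:491--506, 2015.

\bibitem[GLL]{GLL}
J.~E. Greene, S.~Liang, and J.~Luecke. Genus zero simple knots. arXiv:2611.13440.

\bibitem[Guo]{Guo}
Q.~Guo. Lens space surgeries and the Bleiler--Litherland conjecture. arXiv:2609.31757.

\bibitem[HM97]{HM97}
C.~Hayashi and K.~Motegi. Only single twist on unknots can produce composite knots. \emph{Trans. Amer. Math. Soc.}, 349:4465--4479, 1997.

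\bibitem[Hed11]{Hed11}
M.~Hedden. On Floer homology and the Berge conjecture on knots admitting lens space surgeries. \emph{Trans. Amer. Math. Soc.}, 363:949--968, 2011.

\bibitem[Kar26]{Kar26}
N.~Karatzas. \emph{Constraints on low-complexity rational Seifert surfaces for hyperbolic knots in lens spaces}. PhD thesis, University of Miami, 2026.

\bibitem[LMP25]{LMP25}
T.~Li, Y.~Moriah, and T.~Pinsky. Tunnel number one knots satisfy the Berge conjecture. \emph{Geom. Topol.}, 29:3271--3343, 2025.

\bibitem[Ni07]{Ni07}
Y.~Ni. Knot Floer homology detects fibred knots. \emph{Invent. Math.}, 170:577--608, 2007.

\bibitem[NW14]{NW14}
Y.~Ni and Z.~Wu. Heegaard Floer correction terms and rational genus bounds. \emph{Adv. Math.}, 267:360--380, 2014.

\bibitem[Ras]{Ras}
J.~Rasmussen. Lens space surgeries and L-space homology spheres. arXiv:0710.2531.

\bibitem[Rie00]{Rie00}
Y.~Rieck. Heegaard structures of manifolds in the Dehn filling space. \emph{Topology}, 39:619--641, 2000.

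\bibitem[SS]{SS}
M.~Schmalian and S.~Sivek. Lens space surgeries on knots of small genus. arXiv:2609.39260.

\bibitem[Tay]{Tay14}
S.~A. Taylor. Exceptional surgeries on knots with exceptional classes. arXiv:1305.1597.

\end{thebibliography}
\end{document}
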